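\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\CS}{CS}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\Ha}{\mathcal H}
\newcommand{\diff}{\mathrm d}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Volume and topology of anti-self-dual Einstein 4-manifolds]{The volume of an anti-self-dual Einstein 4-manifold bounds its topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article proves that the Euler characteristic of a compact anti-self-dual Einstein 4-manifold of scalar curvature $-12$ is at most a universal multiple of its volume. Equivalently, the constant $2/3$ in the Hitchin--Thorpe inequality can be lowered for these manifolds.

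As consequences, the theorems of Kazhdan--Margulis and Wang extend from locally symmetric spaces to this class: most of the volume has uniformly bounded geometry, and there are only finitely many such manifolds of bounded volume. No bound on the curvature, pointwise or integral, is assumed. The proof rests on the local geometry of metrics with torus and Heisenberg symmetry.
\end{abstract}

\maketitle

\section{Introduction and overview}

Anti-self-dual metrics with commuting Killing fields, such as those of Joyce \cite{J}, Calderbank--Pedersen \cite{CP} and Donaldson--Fine \cite{DF}, are usually studied as a source of examples. They also serve as local models for degeneration, since a collapsing sequence of 4-manifolds acquires Killing fields in the limit. This article uses such models to prove global results about anti-self-dual Einstein manifolds with no symmetry at all.

Compact anti-self-dual Einstein 4-manifolds of non-negative scalar curvature were classified by Hitchin \cite{H1,H2} and Friedrich--Kurke \cite{FK}. The negative case is open, and the only known examples are real or complex hyperbolic. Let $M$ be any such manifold, scaled so that $\Ric=-3g$. We show that three basic properties of the locally symmetric examples hold in general.
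\begin{itemize}
\item
There is a universal constant $C$ with $\chi(M)\le C\Vol(M)$ (Theorem \ref{main}). Equivalently, there is a universal $c>0$ such that the signature satisfies
$$|\tau(M)|\le\left(\tfrac23-c\right)\chi(M).$$
\item
Outside any prescribed fraction of the volume, the curvature and injectivity radius obey bounds which depend only on that fraction (Theorem \ref{KM}).
\item
For each $V$ there are, up to isometry, only finitely many $M$ with $\Vol(M)\le V$ (Theorem \ref{finite}).
\end{itemize}

For locally symmetric spaces these statements are, in turn, the Gauss--Bonnet formula, a form of the Kazhdan--Margulis theorem \cite{KMa}, and Wang's theorem \cite{W}. In general the Gauss--Bonnet formula bounds the volume by $\chi$ and not the reverse, because it contains the uncontrolled term $\int|W^-|^2$. The Hitchin--Thorpe inequality \cite{H1} gives $|\tau|\le\frac23\chi$, with equality for the K3 surface. Theorem \ref{main} says that this ratio cannot be approached when the scalar curvature is negative. Its analogue for K\"ahler--Einstein surfaces is Noether's inequality. The finiteness statement is false for general Einstein metrics, by Anderson's Dehn fillings \cite{A}.

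The closest earlier work is of two kinds. Fine \cite{F} proved smooth compactness for non-collapsing sequences of anti-self-dual Einstein metrics; see also Biquard's obstruction \cite{B}. Cheeger and Tian \cite{CT} studied collapsing Einstein 4-manifolds, assuming a bound on $\int|\Rm|^2$, that is, on $\chi$. We use their $\varepsilon$-regularity theorem throughout. The difficulty here is that we have neither hypothesis, and that in collapsed regions there is no a priori bound on the curvature integral over a unit ball.

The proof compares both $\chi$ and the volume with a count of unit balls, from which nearly one-dimensional ``necks'' are omitted. An estimate for self-dual harmonic forms bounds $\chi$ by this count. So a ball chosen at random carries a bounded amount of curvature. If the count were much larger than the volume, a random ball would also be collapsed, and would look like the quotient of a metric with one, two or three Killing fields. These metrics are analysed in Section \ref{models}. With one or two Killing fields there is a canonical function $z$ with $\Delta z\le-z$, and this is incompatible with conservation of mass under the heat flow. With three, a Chern--Simons invariant prevents the limit from having an end point, so the ball lies in a neck after all.

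The argument is by contradiction and gives no explicit constants. It does not decide whether compact examples exist which are not locally symmetric.

\section{Review of collapsing Einstein 4-manifolds}

\subsection{Conventions}

A metric on an oriented 4-manifold will be called \emph{ASD Einstein} if $\Ric=-3g$ and $W^+=0$. The letters $M$, $M_j$ always denote compact connected ASD Einstein manifolds. The Laplacian is $\Delta=\tr\nabla^2$. Constants $C,c>0$ are universal unless otherwise indicated.

Regard $\Lambda^\pm$ as bundles of skew endomorphisms, normed so that complex structures have length one. Then $\Lambda^+$ has local orthonormal frames $I_1,I_2,I_3=I_1I_2$, and the cross product $a\times b=\frac12[a,b]$ identifies it with $\mathfrak{so}(\Lambda^+)$. Put
$$\omega(X,Y)=\sum_a g(I_aX,Y)I_a,\qquad\text{so that}\quad|\omega(X,Y)|=|X\wedge Y|.$$
The ASD Einstein equations say that the self-dual part of $R(X,Y)$ is $\frac12\omega(X,Y)$. In other words, $\Lambda^+$ has curvature $F=\omega$.

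Call $\E=|\Rm|^2\diff\mathrm{vol}$ the \emph{energy}. Chern--Weil theory gives $\tau\le0$ and
\begin{equation}\label{CW}
\E(M)=8\pi^2\chi,\qquad
2\chi+3\tau=\frac1{4\pi^2}\int_M\langle F\wedge F\rangle=\frac3{2\pi^2}\Vol(M).
\end{equation}
Since $2\chi+3\tau=4-4b_1+5b_+-b_-$ is a positive integer,
\begin{equation}\label{basic}
\Vol(M)\ge\frac{2\pi^2}3,\qquad \chi<6+6b_+.
\end{equation}

Write $v(x)=\Vol B(x,1)$ and $\diff\nu=v^{-1}\diff\mathrm{vol}$. For $Q\subset M$, let $N(Q)$ be the largest size of a 1-separated subset of $Q$. By the Bishop--Gromov inequality, $v(x)\le C(R)v(y)$ whenever $d(x,y)\le R$. Moreover, for $R\ge1$, the $\nu$-measure of the $R$-neighbourhood of $Q$ lies between $cN(Q)$ and $C(R)N(Q)$.

\subsection{Collapsed limits}

\begin{theorem}[Cheeger--Tian {\cite[Theorem 0.8]{CT}}]\label{eps}
There is $\varepsilon_0>0$ such that if $r\le1$ and $\E(B(x,r))\le2\varepsilon_0$, then $|\Rm|\le Cr^{-2}$ on $B(x,r/2)$.
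\end{theorem}

Suppose that $x_j\in M_j$, that $v(x_j)\to0$, and that $\E(B(x_j,R))$ is bounded for each $R$. A subsequence converges in the pointed Gromov--Hausdorff sense to a space $(X,x)$, with $\diff\mathrm{vol}/v(x_j)$ converging to a measure $m$ and the energy to a locally finite measure $\E$. We call this a \emph{collapsed limit}. It is non-compact by (\ref{basic}).

For $y\in X$, let $r(y)\in[0,1]$ be the supremum of the radii $r\le1$ with $\E(\overline B(y,r))\le\varepsilon_0$. The set $\Sigma$ where $r=0$ is closed and discrete, and away from it the collapse has locally bounded curvature. We use the following facts.

\begin{enumerate}
\item[(L1)]
$X$ has a well-defined dimension $n\in\{1,2,3\}$ \cite{CN}. If $n=1$, then $X$ is a line or a half-line and $m=A(t)\diff t$ with $(A^{1/4})''\le\frac34A^{1/4}$ \cite[Theorem 1.1]{KL}. On a line this forces $|A'|\le4A$.

The space $X$ has a symmetric heat kernel $p_t$, which is the limit of those of the $M_j$ \cite{CC,D}. It has total mass one, and Laplacian comparison gives $\int d(x,y)p_t(x,y)\diff m(y)\le Ct$ for $t\ge1$. These facts need no energy bound.

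\item[(L2)]
For $y\notin\Sigma$, the ball $B(y,c\,r(y))$ is the quotient of an ASD Einstein ball, called a \emph{chart}, by a local group of orientation-preserving isometries with nilpotent Lie algebra $\mathfrak n$. The chart is the smooth limit of the metrics pulled back by exponential maps. Overlapping charts are related by isometries which respect the groups. The quotient has curvature at least $-Cr(y)^{-2}$, so its Hausdorff measure $\Ha^n$ is at most $Cr(y)^n$. For a suitable basis $K_1,\dots,K_{4-n}$ of $\mathfrak n$,
$$m=\rho\,\Ha^n,\qquad\rho=|K_1\wedge\dots\wedge K_{4-n}|,$$
and the Laplacian of $(X,m)$ is that of the chart acting on invariant functions \cite{Fu1,Fu2}.

\item[(L3)]
Let $n=1$ and let $J$ be a compact interval which avoids $\Sigma$ and $\partial X$. For large $j$, the part of $M_j$ lying over $J$ is diffeomorphic to $J\times S_j$, where $S_j$ is an infranilmanifold whose holonomy group has universally bounded order. On it there are metrics $\diff t^2+\gamma_j(t)$, with $\gamma_j(t)$ locally left-invariant and of diameter $o(1)$, which differ from $g_j$ by $o(1)$ in every $C^k$ norm. Their local symmetry algebras converge to $\mathfrak n$ \cite{CFG}.
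\end{enumerate}

In (L2) one has $\dim\mathfrak n=4-n$ because the generic isotropy algebra is zero: it acts trivially normal to the orbit, and its action tangent to the orbit is both skew and nilpotent. Facts (L2) and (L3) are local, and hold on any open set where the energy stays bounded. The same framework is used for hyperk\"ahler metrics in \cite{SZ}.

\begin{lemma}\label{hausdorff}
In a collapsed limit, $\Ha^n(B(y,1))\le C(1+\E(B(y,3)))$ for every $y$. If $p\in\Sigma$, then $r\ge\frac12d(\cdot,p)$ near $p$, and $\Ha^n(B(p,s))\le Cs^n$ for small $s$.
\end{lemma}

\begin{proof}
Let $i\ge1$. A point with $2^{-i-1}<r\le2^{-i}$ has energy more than $\varepsilon_0$ within distance $2^{1-i}$. By the doubling property, the set of such points in $B(y,1)$ is covered by at most $C\E(B(y,3))$ of the balls in (L2), each of measure at most $C2^{-in}$. The points with $r>\frac12$ are covered by $C$ such balls. Summing over $i$ gives the first claim.

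The energy of $B(p,s)\setminus\{p\}$ tends to zero with $s$, which gives the bound on $r$. Each small dyadic annulus about $p$ is therefore covered by $C$ of the balls in (L2), and the last claim follows.
\end{proof}

\subsection{Non-collapsed regions}

The next result is essentially Fine's \cite{F}. A short proof is included for completeness.

\begin{lemma}\label{thick}
If $v(x)\ge\varepsilon$, then $|\Rm|\le C(\varepsilon)$ on $B(x,1)$, and the injectivity radius at $x$ is at least $c(\varepsilon)$.
\end{lemma}

\begin{proof}
The second claim follows from the first and the volume bound. By Cheeger--Naber \cite{ChN}, the energy of $B(x,3)$ is at most $C(\varepsilon)$. If the first claim failed, rescaling by factors $r_j^{-1}\to\infty$ at points of almost maximal curvature would give a non-flat Ricci-flat ALE limit with $W^+=0$ \cite{BKN}. Its universal cover is a hyperk\"ahler ALE space. By Kronheimer \cite{K}, this cover contains a 2-sphere on which one of the K\"ahler forms has non-zero integral.

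Map the sphere into $M_j$ and pull back $\Lambda^+$. Since $F=\omega$, the forms $r_j^{-2}F$ converge to the triple of K\"ahler forms. A connection on $S^2$ with curvature $O(r_j^2)$ has a global gauge in which its connection form $a$ is $O(r_j^2)$. So $\int F=\frac12\int[a\wedge a]=O(r_j^4)$. All three periods of the limit vanish, which is a contradiction.
\end{proof}

\section{Metrics with nilpotent symmetry}\label{models}

This section is local. For a Killing field $K$ of an ASD Einstein metric, write $\nabla K=\frac12(\mu+\mu^-)$, with $\mu=\mu_K\in\Lambda^+$ and $\mu^-\in\Lambda^-$. The identity $\nabla_X\nabla K=R(X,K)$ gives
\begin{equation}\label{moment}
\nabla_X\mu=\omega(X,K),\qquad\Delta\mu=2\mu.
\end{equation}
On sections of $\Lambda^+$ one has $\nabla_K=\mathcal L_K+\mu_K\times$. Hence, if $K_1$ and $K_2$ commute,
\begin{equation}\label{commute}
\mu_1\times\mu_2=\omega(K_1,K_2).
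\end{equation}

Given one Killing field, or two which commute, the aim is to find a continuous invariant function $z$, with values in $(0,\infty]$, such that
\begin{equation}\label{super}
\Delta z\le-z,\qquad(\Delta\rho^2)^{-1/2}\le z\le\rho^{-1}.
\end{equation}
Here $\rho$ is $|K|$ or $|K_1\wedge K_2|$. The first inequality is meant in the barrier sense, at points where $z$ is finite.

\subsection{One Killing field}

\begin{lemma}\label{one}
The function $z=\min(|K|^{-1},|\mu|^{-1})$ satisfies {\rm(\ref{super})}.
\end{lemma}

\begin{proof}
By (\ref{moment}), $|\nabla\mu|^2=3|K|^2$ and $|\nabla|\mu||=|K|$. It follows that $\Delta|\mu|^{-1}=-2|\mu|^{-1}$. (This is the known fact that $|\mu|^{-2}g$ is scalar flat \cite{T}.)

Put $a=|\mu|$ and $b=|\mu^-|$. Then $\frac12\Delta\rho^2=3\rho^2+a^2+b^2$, which gives the lower bound on $z$. Also $|\nabla\rho|\le\frac12(a+b)$, so
$$\rho^3\Delta\rho^{-1}=3|\nabla\rho|^2-3\rho^2-a^2-b^2\le2a^2-3\rho^2-\tfrac14(b-3a)^2.$$
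Thus $\Delta\rho^{-1}\le-\rho^{-1}$ wherever $a\le\rho$, that is, wherever $z=\rho^{-1}$.
\end{proof}

\subsection{The toric case}

Let $K_1,K_2$ be linearly independent commuting Killing fields. They are pointwise independent on a dense set. The key to the next lemma is that the orbit space carries a natural hyperbolic metric, as in \cite{J,CP}. What is needed is derived here directly.

\begin{lemma}\label{two}
The function $|\nabla\rho|^2$ extends smoothly over the zeros of $\rho$, and $z=|\nabla\rho|^{-1}$ satisfies {\rm(\ref{super})}.
\end{lemma}

\begin{proof}
Let $G_{ij}=\langle\mu_i,\mu_j\rangle$, so that $\rho^2=\det G$ by (\ref{commute}). Where $\rho>0$, put $u=\log\rho$ and $q=|\nabla u|^2$. A linear change of the $K_i$ only multiplies $\rho$ by a constant, so at a given point we may assume $\mu_i=I_i$. Put $X_i=-I_iK_i$. At this point, (\ref{moment}) and (\ref{commute}) give
$$\nabla G_{ii}=2X_i,\qquad\nabla G_{12}=I_3(X_1-X_2),\qquad g(X_1,X_2)=1.$$
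Hence $\nabla u=X_1+X_2$ and $q=4+|X_1-X_2|^2$. Since $\frac12\Delta G_{ii}=2+3|X_i|^2$,
$$\Delta u=\tfrac12\tr\Delta G-\tfrac12|\nabla G|^2=4+2g(X_1,X_2)=6.$$
The two bounds on $z$ follow from $q\ge4$ and $\Delta\rho^2=12\rho^2+4|\nabla\rho|^2$. The same formulae show that
$$|\nabla\rho|^2=|K_1\otimes\mu_2-K_2\otimes\mu_1|^2+2|K_1\wedge K_2|^2,$$
which is smooth.

It remains to show that $\Delta\psi-|\nabla\psi|^2\ge1$, where $\psi=-\log z=u+\frac12\log q$. By continuity it is enough to do so where $\rho>0$. A point with $q=4$ is a minimum of $q$, and there the left-hand side is at least $6-4$. So assume $q>4$.

Let $B$ be the local orbit space. On invariant functions $\Delta=\Delta_B+\nabla u\cdot\nabla$, so $\Delta_Bu=6-q$. The matrix $G/\rho$ maps $B$ to the space of positive symmetric matrices of determinant one, which is a hyperbolic plane. At the chosen point, the pull-back of the metric of curvature $-1$ is the sum of the squares of the covectors dual to $X_1-X_2$ and $I_3(X_1-X_2)$. This is $(q-4)g_B$. The Gauss curvature of $g_B$ is therefore
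$$4-q+\tfrac12\Delta_B\log(q-4).$$
By the Bochner formula for a function without critical points on a surface, it is also
$$\tfrac12\Delta_B\log q-\dv_B\left(q^{-1}(\Delta_Bu)\nabla u\right).$$
Equating the two expressions gives
$$\Delta q=\Big(\frac1q+\frac1{q-4}\Big)|\nabla q|^2+\frac{4(q-3)}q\,g(\nabla u,\nabla q)+(q-4)(4q-18).$$
Consequently
\begin{align*}
\Delta\psi-|\nabla\psi|^2
&=1+\frac{(q-6)^2}q+\frac{q-6}{q^2}\,g(\nabla u,\nabla q)+\frac{q+4}{4q^2(q-4)}|\nabla q|^2\\
&\ge1+\Big|\frac{q-6}q\nabla u+\frac{\nabla q}{2q}\Big|^2.\qedhere
\end{align*}
\end{proof}

\subsection{Three Killing fields}

Suppose that a three-dimensional nilpotent algebra $\mathfrak n$ acts locally freely. These metrics are known explicitly (see, for example, \cite{CP,LL}), but an intrinsic description is more convenient here.

Let $K\ne0$ be central. Then $|\mu|$ is constant on orbits. It is non-zero, since by (\ref{moment}) $\mu$ cannot vanish along a whole orbit. Let $e_0=\partial_t$ be the unit normal along which $|\mu|$ decreases, and call this direction \emph{downwards}. Put $\sigma=|K|/|\mu|$.

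\begin{lemma}\label{three}
Moving downwards, lengths along $K$ shrink at the logarithmic rate $\kappa_1$, and lengths in the orbit orthogonal to $K$ at the rate $\kappa_2$, where
$$\kappa_1=\sigma^{-1}+\beta,\qquad\kappa_2=\sigma-\beta,\qquad\beta=\tfrac12\sigma(\sigma^2-1).$$
The structure constant of an adapted invariant orthonormal frame of the orbit is $\pm2\beta$. Moreover $\sigma'=\frac12(\sigma^2-1)(2-\sigma^2)$. If the metric is defined for all $t\in\R$, then $\kappa_1,\kappa_2\ge2^{-1/2}$.
\end{lemma}

\begin{proof}
Choose the frame $e_a=I_ae_0$ with $e_1=K/|K|$. The gradient of $|\mu|$ is normal to the orbits, so (\ref{moment}) gives $\mu=-|\mu|I_1$ and $|\mu|'=-|K|$. The vector $\nabla_KK$ is also normal. It follows that
$$\nabla K=|K|(-\kappa_1\,e_0\wedge e_1+\beta\,e_2\wedge e_3)$$
for some function $\beta$, where $e_0\wedge e_1$ sends $e_0$ to $e_1$. Taking self-dual parts gives $\kappa_1-\beta=\sigma^{-1}$.

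Let $Y$ lie in the span of $e_2,e_3$. By (\ref{moment}), $(\nabla_YI_1)e_1=\sigma Y$, and also $\nabla_Ye_1=\beta I_1Y$. Differentiating $e_0=-I_1e_1$ gives $\nabla_Ye_0=(\beta-\sigma)Y$, which is the formula for $\kappa_2$.

The orbit fibres over a flat plane with structure constant $\pm2\beta$, so its scalar curvature is $-2\beta^2$. The Gauss equation reads $\beta^2+2\kappa_1\kappa_2+\kappa_2^2=3$, and this determines $\beta$. Then $\sigma'=\sigma(\sigma-\kappa_1)$ is the stated equation. A solution with $\sigma<1$ reaches zero in finite time, and one with $\sigma>\sqrt2$ blows up in finite backward time. So a global solution has $1\le\sigma\le\sqrt2$, which gives the last claim.
\end{proof}

If $\mathfrak n$ is abelian, then $\beta=0$ and $\sigma=\kappa_1=\kappa_2=1$. So neither $\sigma$ nor the downward direction depends on the choice of $K$.

Along an orbit, $\Lambda^+$ has a flat connection $\nabla^0$ whose parallel sections are the invariant ones. Write $\nabla=\nabla^0+a$. The Chern--Simons form
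$$\CS=\langle a\wedge F\rangle-\tfrac16\langle a\wedge[a\wedge a]\rangle$$
is the transgression of $\langle F\wedge F\rangle=6\,\diff\mathrm{vol}$.

\begin{lemma}\label{CS}
On an orbit oriented by the downward normal, $\CS$ is $-(\sigma+\sigma^{-1})$ times the volume form.
\end{lemma}

\begin{proof}
As a matrix in the frames $e_i$, $I_i$, the form $a$ satisfies $\CS(e_1,e_2,e_3)=\tr a-\det a$. Now $a(K')=\mu_{K'}$ for every $K'\in\mathfrak n$, so $a(e_1)=-\sigma^{-1}I_1$. Applying (\ref{commute}) to $K$ and $K'$ shows that $a(e_i)\equiv-\sigma I_i$ modulo $I_1$ for $i=2,3$. Thus $\tr a=-\sigma^{-1}-2\sigma$ and $\det a=-\sigma$.
\end{proof}

\section{The geometry of collapsed limits}

\subsection{Limits of dimension two and three}

Let $X$ be a collapsed limit with $n=2$ or $3$. In each chart, the density $\rho$ fixes the basis of $\mathfrak n$ up to a matrix of determinant $\pm1$. So Lemmas \ref{one} and \ref{two} define a single function $z$ on $X\setminus\Sigma$. Let $P_t$ denote the heat semigroup.

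\begin{proposition}\label{heat}
For all $t>0$, $P_tz\le e^{-t}z$.
\end{proposition}

\begin{proof}
The main point is that each $p\in\Sigma$ has zero capacity. In this part of the proof, constants may depend on $X$ and $p$. Let $s=d(\cdot,p)$, and choose $s_0$ so that the last two conclusions of Lemma \ref{hausdorff} hold for $s\le2s_0$.

Let $h_\epsilon$ minimise the Dirichlet integral among functions equal to $0$ for $s\le\epsilon$ and to $1$ for $s\ge s_0$. As $\epsilon\to0$, the minima decrease to a number $\Phi$, which we must show is zero. The $h_\epsilon$ increase to a function $h$ with finite Dirichlet integral, harmonic for $0<s<s_0$. For any Lipschitz $\eta$ which vanishes near $p$ and equals $1$ for $s\ge s_0$,
\begin{equation}\label{flux}
\Phi=\int g(\nabla h,\nabla\eta)\,\rho\,\diff\Ha^n.
\end{equation}
The function $z$ is positive and superharmonic, and is bounded below on $\{s=s_0\}$. The maximum principle gives $h_\epsilon\le Cz$, and so $h\le Cz$. The gradient estimate for positive harmonic functions, applied in charts, then gives
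$$|\nabla h|\le Cz/s\qquad\text{for }s\le s_0/2.$$

If $n=3$, take $\eta$ to rise from $0$ to $1$ across $\{\epsilon\le s\le2\epsilon\}$. Since $z\rho\le1$, equation (\ref{flux}) and Lemma \ref{hausdorff} give $\Phi\le C\epsilon$. So $\Phi=0$.

If $n=2$, take $\eta=\eta_1\eta_2$. Here $\eta_1$ is a logarithmic cut-off in $s$. By Lemma \ref{hausdorff} it can be chosen with $\int|\nabla\eta_1|^2\diff\Ha^2$ arbitrarily small. On $\{s<s_0\}$, the function $\eta_2$ equals $1$ where $\log\rho\le T$, equals $0$ where $\log\rho\ge2T$, and is linear in $\log\rho$ in between. Take $T$ so large that $\eta_2=1$ for $s\ge s_0/2$. Since $z|\nabla\rho|=1$,
$$\Phi\le\|\nabla h\|_{L^2(m)}\,e^T\Big(\int|\nabla\eta_1|^2\diff\Ha^2\Big)^{1/2}+\frac CT\int_{s<s_0}\frac{\diff\Ha^2}s.$$
The last integral is finite. Choosing first $T$ and then $\eta_1$ shows that $\Phi=0$.

Since $\Sigma$ has zero capacity, $P_t$ is the limit of the Dirichlet heat semigroups of an exhaustion of $X\setminus\Sigma$. For each constant $T$, the function $\min(e^{-t}z,T)$ is a non-negative, locally Lipschitz supersolution of the heat equation on $X\setminus\Sigma$. The comparison principle gives $P_t\min(z,T)\le e^{-t}z$. Now let $T\to\infty$.
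\end{proof}

\subsection{Limits of dimension one}

\begin{proposition}\label{line}
A collapsed limit with $n=1$ is a line. The downward direction is the same at all points outside $\Sigma$, and a downward half-line has finite measure.
\end{proposition}

\begin{proof}
Let $t$ be an arc-length coordinate on $X$. For $t\notin\Sigma\cup\partial X$, take the cross-section $S_j(t)$ from (L3), oriented by $\partial_t$. The left-invariant sections define a flat connection on $\Lambda^+|_{S_j(t)}$, with finite holonomy of bounded order. (The bundles $\Lambda^+$ of the two nearby metrics in (L3) are identified by an isometry close to the identity.) Put
$$\Theta_j(t)=-\frac16\int_{S_j(t)}\CS.$$
By Lemma \ref{CS}, $\Theta_j(t)/v(x_j)$ converges to
$$\Theta(t)=\pm\tfrac16(\sigma+\sigma^{-1})A(t),$$
with the plus sign exactly when $\partial_t$ points downwards. In particular $|\Theta|\ge A/3$.

Let $U_j$ be the compact region between $S_j(t_1)$ and $S_j(t_2)$, where $t_1<t_2$. It may contain points of large curvature. The Chern--Simons invariant in $\R/\mathbb Z$ of a flat connection with finite holonomy is annihilated by the order of the holonomy group \cite{CS}. By Chern--Weil theory,
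$$\Vol(U_j)-\Theta_j(t_1)+\Theta_j(t_2)$$
therefore lies in a fixed discrete subgroup of $\R$. Each term tends to zero, so the sum vanishes for large $j$. Dividing by $v(x_j)$ and taking the limit gives
\begin{equation}\label{theta}
\Theta(t_1)-\Theta(t_2)=m([t_1,t_2]).
\end{equation}

Thus $\Theta$ extends to an absolutely continuous function on $X$, with $|\Theta'|=A\le3|\Theta|$. By Gronwall's inequality it vanishes nowhere on $X$. If $X$ were the half-line $[0,\infty)$, the same argument applied to the region cut off by $S_j(t)$ would give $\Theta(t)=-m([0,t])$, and so $\Theta(0)=0$. Hence $X$ is a line. Orient it so that $\Theta>0$. Then $\partial_t$ always points downwards, and $m([0,\infty))\le\Theta(0)$ by (\ref{theta}).
\end{proof}

\section{The Euler characteristic and the volume}

\subsection{Counting harmonic forms}

Call $x\in M$ a \emph{$\delta$-neck point} if the pointed ball $B(x,\delta^{-1})$ is within Gromov--Hausdorff distance $\delta$ of the interval $(-\delta^{-1},\delta^{-1})$, pointed at $0$. We bound $b_+$ by counting balls, in the manner of Gromov and Gallot (see \cite{G}). The additional observation is that necks need not be counted.

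A closed self-dual form $\varphi$ satisfies $\Delta\varphi=-4\varphi$. Commuting $\nabla$ past $\Delta$ introduces only the Ricci tensor and the parallel tensor $F$, so $\Delta|\nabla\varphi|\ge-C|\nabla\varphi|$ weakly. The Caccioppoli and mean value inequalities, whose constants depend only on the Ricci bound, give
\begin{equation}\label{gradient}
|\nabla\varphi(y)|\le C\sup_{B(y,1)}|\varphi|.
\end{equation}

\begin{lemma}\label{continuation}
There is $\lambda>0$ such that, for every $E$, there is $\delta>0$ with the following property. Let $x$ be a $\delta$-neck point with $\E(B(x,10))\le E$. Let $\varphi$ be a closed self-dual form with $|\varphi(x)|=1$ and $|\varphi|\le e^{5\lambda}$ on $B(x,5)$. Then $|\varphi|>e^{-\lambda}$ on $\overline B(x,1)$.
\end{lemma}

\begin{proof}
First consider a metric as in Lemma \ref{three} with $|A'|\le4A$. Since
$$|A'/A|=|\kappa_1+2\kappa_2|=\left|\sigma^{-1}+\tfrac52\sigma-\tfrac12\sigma^3\right|,$$
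$\sigma$ lies in a fixed compact subset of $(0,\infty)$. So $\beta$, $\kappa_1$ and $\kappa_2$ are bounded. An invariant self-dual form $\varphi=\diff t\wedge\alpha+*\alpha$ which is closed satisfies $\partial_t(*\alpha)=\diff\alpha$, where $*$ and $\diff$ are taken along the orbit. Moreover $|\diff\alpha|\le2|\beta||\alpha|$. Hence $|\partial_t|\varphi||\le\lambda_0|\varphi|$ for a universal $\lambda_0$. Put $\lambda=\lambda_0+1$.

Suppose that for some $E$ there are counterexamples with $\delta\to0$. The limit is a line, and $(-10,10)$ contains finitely many points of $\Sigma$. By (\ref{gradient}), a subsequence of $|\varphi_j|$ converges uniformly on $[-3,3]$ to a Lipschitz function $w$ with $w(0)=1$. In each chart, a subsequence of $\varphi_j$ converges smoothly to an invariant closed self-dual form. By (L1) and the first paragraph, $|w'|\le\lambda_0w$ outside a finite set. So $w\ge e^{-\lambda_0}$ on $[-1,1]$, a contradiction.
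\end{proof}

\begin{proposition}\label{count}
There is $\delta_0\in(0,10^{-3})$ such that, if a non-empty closed set $Q\subset M$ contains every point which is not a $\delta_0$-neck point, then $\chi(M)\le CN(Q)$.
\end{proposition}

\begin{proof}
Let $E$ be a large number, to be fixed below, and take $\delta_0$ from Lemma \ref{continuation}. Let $Q'$ be the closure of the union of $Q$ and the points $x$ with $\E(B(x,10))>E$. By (\ref{CW}),
$$N(Q')\le N(Q)+C\chi/E.$$
Put $f=d(\cdot,Q')$. For a small universal $\epsilon$, choose an $\epsilon$-dense subset $Z$ of $\{f\le1\}$ with at most $CN(Q')$ points.

Suppose that a closed self-dual form $\varphi\ne0$ vanishes on $Z$. Let $x$ maximise $e^{-\lambda f}|\varphi|$, and scale so that $|\varphi(x)|=1$. Then
$$|\varphi(y)|\le e^{\lambda(f(y)-f(x))}\le e^{\lambda d(x,y)}\qquad\text{for all }y.$$
If $f(x)\le1$, then (\ref{gradient}) gives $1\le Ce^{2\lambda}\epsilon$, which is false for small $\epsilon$. If $f(x)>1$, then Lemma \ref{continuation} applies at $x$. But the point $y$ at distance $1$ from $x$ along a shortest path to $Q'$ has $|\varphi(y)|\le e^{-\lambda}$. This is again a contradiction.

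Evaluation on $Z$ is therefore injective, so $b_+\le3|Z|$. By (\ref{basic}), $\chi\le CN(Q)+C\chi/E$, with $C$ independent of $E$. Take $E=2C$.
\end{proof}

Call a set $Q$ as in Proposition \ref{count} \emph{admissible}. Away from an admissible set, $M$ has linear growth.

\begin{lemma}\label{linear}
If $Q$ is admissible and $f=d(\cdot,Q)$, then $\nu\{L\le f\le L+1\}\le CN(Q)$ for all $L\ge0$.
\end{lemma}

\begin{proof}
Put $N_L=N(\{f=L\})$. The set in question lies within distance $1$ of $\{f=L\}$, and $N_L\le CN(Q)$ for $L\le6$. So it suffices to show that $N_L\le N_{L-3}$ for $L\ge6$.

Given $x$ with $f(x)=L$, let $x'$ be the point at distance $3$ along a shortest path to $Q$. Then $x'$ is a $\delta_0$-neck point. In the approximate coordinate $t$ centred at $x'$, with $x$ at $t=3$, we have $f=L-3+t+O(\delta_0)$ for $|t|\le3$. Suppose that $f(y)=L$ and $d(x',y')<1$. Since $f(y')=L-3$, the point $y'$ lies at $t=O(\delta_0)$. So $y$ lies at $t=\pm3+O(\delta_0)$, and the sign is positive because $f(y)=L$. Hence $d(x,y)<1$. The map $x\mapsto x'$ thus takes 1-separated sets injectively to 1-separated sets.
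\end{proof}

\subsection{Choosing the base point at random}

The next proof uses the local limits of Benjamini--Schramm \cite{BS} and the mass transport principle (see \cite{AL}).

\begin{proposition}\label{random}
Let $Q_j\subset M_j$ be admissible, and suppose that $\Vol(M_j)/N(Q_j)\to0$. Then, along a subsequence, there are points $x_j\in Q_j$ such that $(M_j,x_j)$ has a collapsed limit which is a line.
\end{proposition}

\begin{proof}
\emph{The limit measure.} Consider the Polish space of pointed proper length spaces $(X,x)$ equipped with two locally finite measures $m,\E$ and a 1-Lipschitz function $f\ge0$, with the pointed measured Gromov--Hausdorff topology. Each $x\in M_j$ determines an element, with $m=\diff\mathrm{vol}/v(x)$ and $f=d(\cdot,Q_j)$. Let $\PP_j$ be the image of the measure $\nu/N(Q_j)$. By Lemma \ref{linear} and Proposition \ref{count}, for $L,R\ge1$,
\begin{equation}\label{tight}
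\PP_j\{f\le1\}\ge c,\quad\PP_j\{f\le L\}\le CL,\quad\int\E(B(x,R))\,\diff\PP_j\le C(R).
\end{equation}
Together with Gromov's compactness theorem, this shows that the $\PP_j$ are tight on each set $\{f\le L\}$. A subsequence therefore converges to a measure $\PP$, against bounded continuous functions supported in such sets. The limit also satisfies (\ref{tight}).

In $M_j$, the points with $v\ge\epsilon$ have $\nu$-measure at most $\Vol(M_j)/\epsilon$, which is $o(N(Q_j))$. So every point in the support of $\PP$ is a collapsed limit of pointed manifolds $(M_j,x_j)$. On such a limit, write $v(y)=m(B(y,1))$ and $\diff\nu=v^{-1}\diff m$.

Let $T(x,y)\ge0$ be a Borel function of the doubly pointed space, unchanged by rescaling $m$. Then
\begin{equation}\label{MTP}
\iint T(x,y)\,\diff\nu(y)\,\diff\PP=\iint T(y,x)\,\diff\nu(y)\,\diff\PP.
\end{equation}
For $\PP_j$ this is Fubini's theorem. It passes to the limit when $T$ is bounded, continuous and supported where $f(x)+d(x,y)$ is bounded. It then holds for all $T$, as an equality of measures. In particular, the base point almost surely avoids any Borel family of $m$-null sets.

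\emph{Limits of dimension two and three have measure zero.} Let $\Omega$ be the set of limits with $n\ge2$; it does not depend on the base point. On a set of full measure in $X$, the quantities $n$, $\rho$ and $\Delta\rho^2$ are obtained from $(X,m)$ as limits of integrals over small balls. So they are Borel functions of the pointed space.

Apply (\ref{MTP}) to the function equal to $v(x)/\rho(x)$ when $X\in\Omega$, $f(x)\le L$ and $d(x,y)<1$, and to zero otherwise. With Lemma \ref{hausdorff} and (\ref{tight}), this gives
\begin{equation}\label{integrable}
\int_{\Omega\cap\{f\le L\}}\frac v\rho\,\diff\PP
\le C\int_{\{f\le L+1\}}\Ha^n(B(x,1))\,\diff\PP\le CL.
\end{equation}

Define $\phi=\min(1,v\,(\Delta\rho^2)^{-1/2})$ on $\Omega\cap\{f\le1\}$, and $\phi=0$ elsewhere. By (\ref{super}), $\phi/v\le z\le\rho^{-1}$. So Proposition \ref{heat} gives
$$P_t(\phi/v)\le e^{-t}\rho^{-1}.$$
For $t\ge1$, let $T(x,y)=\phi(x)\,p_t(x,y)\,v(y)$ if $f(y)\le L$, and $T(x,y)=0$ otherwise. By (L1) we may take $L=Ct$ so that, whenever $f(x)\le1$, at least half the mass of $p_t(x,\cdot)$ lies in $\{f\le L\}$. Then (\ref{MTP}) and (\ref{integrable}) give
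$$\frac12\int\phi\,\diff\PP\le\int_{\Omega\cap\{f\le L\}}v\,P_t(\phi/v)\,\diff\PP\le Cte^{-t}.$$
Letting $t\to\infty$ shows that $\int\phi\,\diff\PP=0$. Since $\phi>0$ almost everywhere on $\Omega\cap\{f\le1\}$, this set has measure zero.

On the other hand, $\PP\{f\le1\}>0$. So there is a collapsed limit with $n=1$ and $f(x)\le1$. It is a line by Proposition \ref{line}. Moving the base points a bounded distance puts them in $Q_j$.
\end{proof}

\subsection{The inequality}

For $\delta>0$, let $Q_\delta\subset M$ be the closure of the set of points which fail to be both $\delta$-neck points and $\delta_0$-neck points. If it is non-empty, it is admissible. A sequence of manifolds pointed in $Q_\delta$ cannot converge to a line. So Proposition \ref{random} gives
\begin{equation}\label{core}
N(Q_\delta)\le C(\delta)\Vol(M).
\end{equation}

\begin{theorem}\label{main}
There are constants $C,c>0$ such that every compact oriented 4-manifold with $\Ric=-3g$ and $W^+=0$ satisfies
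$$\chi(M)\le C\Vol(M),\qquad|\tau(M)|\le\left(\tfrac23-c\right)\chi(M).$$
\end{theorem}

\begin{proof}
If $Q_{\delta_0}$ is non-empty, the first inequality follows from Proposition \ref{count} and (\ref{core}). If it is empty, a single point is admissible, so $\chi\le C$, and (\ref{basic}) applies. The second inequality follows from the first, because $2\chi-3|\tau|=3\Vol(M)/2\pi^2$.
\end{proof}

\section{Bounded geometry and finiteness}

\subsection{Most of the volume is thick}

\begin{theorem}\label{KM}
For every $\eta>0$ there is $\epsilon>0$ such that, in any compact oriented 4-manifold with $\Ric=-3g$ and $W^+=0$, the injectivity radius is at least $\epsilon$ and $|\Rm|\le\epsilon^{-1}$ outside a set of volume at most $\eta\Vol(M)$.
\end{theorem}

\begin{proof}
There is $\delta>0$ with the following property: if $x$ is a $\delta$-neck point and $\E(B(x,\delta^{-1}))\le\varepsilon_0$, then $v(y)\ge2v(x)$ for some $y\in B(x,1)$. Indeed, a sequence of counterexamples with $\delta\to0$ would converge to a line with $\Sigma=\emptyset$. By Lemma \ref{three}, $A'\le-2A$ in the downward direction. So moving upwards a distance $\frac12$ multiplies $v$ by at least $e>2$, a contradiction.

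Let $Q$ be the closure of the union of $Q_\delta$ and the points with $\E(B(x,\delta^{-1}))>\varepsilon_0$. It contains the maxima of $v$, so it is admissible. By (\ref{core}) and Theorem \ref{main}, $N(Q)\le C\Vol(M)$. Put $f=d(\cdot,Q)$. Iterating the property above, and using that $v$ is universally bounded, gives $v\le C2^{-f}$. So, by Lemma \ref{linear},
$$\Vol\{v\le s\}=\int_{\{v\le s\}}v\,\diff\nu\le C\Vol(M)\sum_{L=0}^\infty\min(s,2^{-L}).$$
The sum tends to zero with $s$. Lemma \ref{thick} completes the proof.
\end{proof}

\subsection{Finiteness}

It remains to bound the diameter, which is done by following a neck downwards. A \emph{collar of width $w$} is an embedded region $[-1,1]\times S\subset M$, with $S$ closed and connected, on which $g$ is $1.01$-bi-Lipschitz to a metric $\diff t^2+\gamma(t)$ whose slices have diameter at most $w$. The points of $\{0\}\times S$ are its \emph{centres}.

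\begin{lemma}\label{descent}
There are $w_0,R_0>0$ with the following property. Let $x$ be a centre of a collar of width $w\le w_0$, with $\E(B(x,R_0))\le\varepsilon_0$. Then there is a collar of width $w/2$ with a centre $y$ such that $v(y)\le v(x)/2$.
\end{lemma}

\begin{proof}
Take counterexamples with $w_j\to0$ and radii $R_j\to\infty$. They have a collapsed limit which contains an open arc and has $\Sigma=\emptyset$. It is a line, by Proposition \ref{line}. By (L3) and Lemma \ref{three}, for large $j$ there is a region $[-20,20]\times S_j$, with $x_j$ in the middle slice, on which $g_j$ is $o(1)$-close to a metric $\diff t^2+\gamma_j(t)$ with $\partial_t\gamma_j\le-\gamma_j$.

Each segment $[-\frac12,\frac12]\times\{s\}$ lies in the original collar. Its ends are at distance about $\frac12$ from $x_j$ and about $1$ from each other, so they lie on opposite sides of the central slice of that collar. Projection along these segments therefore maps the central slice onto $\{0\}\times S_j$. This map is 2-Lipschitz, so $\gamma_j(0)$ has diameter at most $2w_j$.

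Hence $[9,11]\times S_j$ is a collar of width $2e^{-9/2}w_j<w_j/2$. Since $A'\le-2A$, its centres have $v\le v(x_j)/2$ for large $j$. This is a contradiction.
\end{proof}

\begin{theorem}\label{finite}
For each $V$ there are, up to isometry, only finitely many compact oriented 4-manifolds with $\Ric=-3g$, $W^+=0$ and volume at most $V$.
\end{theorem}

\begin{proof}
Let $M_j$ be pairwise non-isometric, with $\Vol(M_j)\le V$. We pass to subsequences without comment. By Theorem \ref{main}, the total energy is bounded. So the points with $\E(B(x,R_0))>\varepsilon_0$ lie within distance $2R_0$ of points $b_j^1,\dots,b_j^k$, where $k$ is independent of $j$.

Call a sequence $x_j\in M_j$ \emph{thin} if it has a collapsed limit with $n=1$. We claim that a thin sequence $x_j$ gives rise to another, $y_j$, such that $v(y_j)/v(x_j)\to0$ and $d(y_j,b_j^i)\le2R_0$ for some $i$.

By Proposition \ref{line}, the limit at $x_j$ is a line whose downward half has finite measure. Also, $\Sigma$ is finite. Using (L3) far down this line and a diagonal argument, we find centres $x_j'$ of collars of width $o(1)$, with $v(x_j')/v(x_j)\to0$. For each large $j$, apply Lemma \ref{descent} repeatedly, starting from $x_j'$. The process stops, because $v$ has a positive minimum on $M_j$. It can stop only within distance $2R_0$ of some $b_j^i$. The stopping points $y_j$ are centres of collars of width $o(1)$, so they form a thin sequence. This proves the claim.

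Suppose that a thin sequence exists, and apply the claim $k+1$ times. Two of the resulting sequences stay close to the same $b_j^i$, and the ratio of their values of $v$ tends to zero. This contradicts the Bishop--Gromov inequality. So there is no thin sequence.

Proposition \ref{random}, with $Q_j=M_j$, now shows that $N(M_j)$ is bounded, and hence so is the diameter. By (\ref{basic}), $v$ is uniformly bounded below. Lemma \ref{thick} bounds the curvature and the injectivity radius. So a subsequence converges smoothly, modulo diffeomorphisms, to a compact ASD Einstein manifold.

Finally, an Einstein metric on a compact oriented 4-manifold whose curvature operator is negative definite on $\Lambda^+$ is locally rigid: every nearby Einstein metric with the same constant is isometric to it (Fine--Krasnov--Singer \cite[Theorem 1.1]{FKS}). So the $M_j$ in the subsequence are eventually all isometric, a contradiction.
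\end{proof}

\end{document}
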